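\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\awn}{\mathrm{awn}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}
\title{Motivic reconstruction of schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected variety of positive dimension, over any field that is not algebraic over a finite field, is determined up to universal homeomorphism by its tensor triangulated category of rational motivic sheaves, and also by its stable motivic homotopy category. For normal schemes of dimension at least two, the same holds over every field and over $\Z$. Neither the base field nor the Tate twist is part of the data.
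\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A theorem of Balmer \cite{Bal} recovers a noetherian scheme from its tensor triangulated category of perfect complexes. The functions reappear there as endomorphisms of the unit object. For constructible or motivic sheaves these endomorphisms do not include the functions, and it is unclear whether the scheme is remembered at all. Grothendieck conjectured that it is in the case of \'etale topoi over finitely generated fields (cf.\ \cite{CHW}). Koll\'ar, Lieblich, Olsson and Sawin raised the question of an analogue of Balmer's theorem for constructible \'etale sheaves (cf.\ \cite{KLOS1}, Introduction). We treat the corresponding question for motivic sheaves.

For a noetherian scheme $X$ of finite dimension, let
\[ \DM(X) \]
be the tensor triangulated category of constructible motives with rational coefficients (cf.\ \S\,1.1). It depends only on the absolute weak normalization $X^{\awn}$. This is the seminormalization of $X_{\mathrm{red}}$ if $X$ is a $\Q$-scheme, the perfection if $X$ is an $\F_p$-scheme, and $X$ itself if $X$ is normal and flat over $\Z$. The problem is whether $\DM(X)$ forgets anything else.

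\begin{intthm}
Let $X$ and $X'$ be connected separated schemes satisfying one of the following conditions:
\begin{itemize}
\item[(a)] $X$ and $X'$ are of finite type over fields $k$ and $k'$, $\dim X\ge1$, and $k$ is not algebraic over a finite field;
\item[(b)] $X$ and $X'$ are normal, each is of finite type over some field or over $\Z$, and $\dim X\ge2$.
\end{itemize}
Then
\[ X^{\awn}\cong X'^{\awn}\quad\text{if and only if}\quad \DM(X)\simeq\DM(X'), \]
where $\simeq$ denotes an equivalence of tensor triangulated categories.
\end{intthm}

Earlier reconstruction theorems of a comparable kind use one of three invariants.
\begin{itemize}
\item The \'etale topos determines varieties over a fixed infinite finitely generated field (Voevodsky \cite{Vo}, Carlson--Haine--Wolf \cite{CHW}, Berens \cite{Be}) or sub-$p$-adic field (Carlson--Stix \cite{CS}). These results also describe morphisms, which we do not consider.
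\item The Zariski space determines normal projective varieties of characteristic zero in dimension at least four, and in dimensions two and three over suitable fields \cite{KLOS2}. Castle and O'Gorman \cite{CO} treat quasi-projective varieties over uncountable algebraically closed fields of any characteristic. The Zariski space determines neither curves nor surfaces over $\overline{\F}_p$.
\item Milnor $K$-theory determines function fields of dimension at least two over algebraically closed or finite fields \cite{BT,CP,OAI}, and fields of large absolute transcendence degree \cite{To}.
\end{itemize}
Theorem A covers curves and singular varieties over fields such as $\mathbb C$, $\mathbb R$ and $\overline{\Q}$, as well as normal surfaces over $\overline{\F}_p$. Its proof uses none of these reconstruction theorems.

The implication from left to right is known (cf.\ Proposition \ref{easy}). For the converse, we first recover the Zariski space from tensor idempotents. Two difficulties remain. First, the invertible motives have not been classified, so an equivalence is not known to preserve the Tate object. We show that it does so on fibres, and use $\ell$-adic realizations on arithmetic models to turn morphisms into units. This use of Kummer theory follows Voevodsky \cite{Vo}. Second, we see the values of a unit only modulo roots of unity, and only through unknown linear maps. To recover addition from these data, we prove a rational substitute for Uchida's lemma \cite{Uc} (cf.\ Proposition \ref{add}).

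In the last section we deduce that the stable motivic homotopy category $\SH(X)$ also determines $X^{\awn}$ in cases (a) and (b). We then show that the conclusion of Theorem A fails for non-normal varieties over finite fields, in every positive dimension. Our method does not decide the cases of spectra of fields, of normal curves over algebraic extensions of $\F_p$, or of number rings.

\section{Motives and units}

This section collects the facts on motives that we use, and proves two results on units (Propositions \ref{add} and \ref{real}). A \emph{variety} is a reduced separated scheme of finite type over a field. Locally closed subsets carry their reduced structure. For a ring $R$ we put $R^\times_\Q:=R^\times\otimes\Q$, written additively, and denote the class of a unit $u$ by $[u]$.

\subsection{Categories of motives}

By $\DM(X)$ we mean the category of constructible Beilinson motives (\cite{CD1}, Definition 15.1.1). Write $\one$ for its unit and put
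\[ \G:=\one(1)[1]. \]
We use the following properties.
\begin{itemize}
\item[(M1)] Pull-backs are tensor functors, and there are localization triangles. On schemes of finite type over a field or over $\Z$ there are six operations, with proper base change and projection formulas (\cite{CD1}, \S\,15.2).
\item[(M2)] If a noetherian scheme $X$ of finite dimension is a cofiltered limit of such schemes $X_i$, with affine dominant transition maps, then $\DM(X)$ is the colimit of the $\DM(X_i)$ (\cite{CD1}, \S\S\,4.3, 14.3).
\item[(M3)] On a connected regular scheme, $\End(\one)=\Q$. If $W$ is a smooth variety or the spectrum of a field, then functorially
\[ \Hom(\one,\G)=\cO(W)^\times_\Q,\qquad \Hom(\one,\G[1])=\mathrm{Pic}(W)\otimes\Q, \]
and $\Hom(\G,\one[n])=0$ for all $n$. For the inclusion $i$ of a smooth divisor in a smooth variety, $i^!\one\cong\G^{-1}[-1]$ (\cite{CD1}, \S\S\,14.2, 14.4).
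\item[(M4)] Over a field every object is dualizable, and $\one\to\pi_*\one$ splits for every finite \'etale surjection $\pi$ (\cite{CD1}, \S\S\,4.4, 14.3). Hence pull-back along a separable algebraic field extension is faithful.
\item[(M5)] On schemes of finite type over $\Z[1/\ell]$ there is an exact tensor functor $\DM(X)\to D^b_c(X,\Q_\ell)$, compatible with pull-back. It sends $\G$ to $\Q_\ell(1)[1]$, and the class of a unit to its Kummer class (\cite{Ay2}; \cite{CD2}, \S\,7.2).
\item[(M6)] There is a decomposition $\SH(X)_\Q=\SH(X)^+_\Q\times\SH(X)^-_\Q$, compatible with pull-back, and $\DM(X)$ is the category of compact objects of the first factor (\cite{CD1}, \S\,16.2).
\end{itemize}
A unit $f$ on a possibly singular variety $V$ has a class $\{f\}\in\Hom_V(\one,\G)$, obtained by pull-back from the multiplicative group. One has $\{fg\}=\{f\}+\{g\}$. By (M1), (M2) and noetherian induction, an object whose restriction to every point is zero is itself zero.

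\subsection{Universal homeomorphisms}

\begin{prop}\label{easy}
If $X^{\awn}\cong X'^{\awn}$, then $\DM(X)\simeq\DM(X')$.
\end{prop}

\begin{proof}
Pull-back along a universal homeomorphism, such as $X^{\awn}\to X$, is an equivalence on $\SH(-)_\Q$ (\cite{EK}, Theorem 2.1.1). Now apply (M6).
\end{proof}

\subsection{Units modulo roots of unity}

A field is \emph{locally finite} if it is algebraic over a finite field. For every other field $\kappa$, the space $\kappa^\times_\Q$ has infinite dimension.

Let $\Omega$ be an algebraically closed field and $\mu$ its group of roots of unity. Then $\Omega^\times_\Q=\Omega^\times/\mu$, and we call a representative of a class a \emph{lift} of it. Let $p$ be the characteristic exponent of $\Omega$, and $\Fr$ the $p$-th power map. In characteristic zero, $p=1$ and $\Fr$ is the identity.

\begin{lemma}\label{generic}
Let $t\in\Omega^\times\setminus\mu$ and $Q\in\Omega[Z_1,\dots,Z_m,T]$. There is an $N_0$ such that, for all $N\ge N_0$ and all $\zeta\in\mu^m$, the equality $Q(\zeta,t^N)=0$ implies that $Q(\zeta,T)$ is the zero polynomial.
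\end{lemma}

\begin{proof}
Let $\Omega_0$ be the algebraic closure of the prime field. Expanding the coefficients in a basis of $\Omega$ over $\Omega_0(t)$ and clearing denominators, we may assume that they lie in $\Omega_0[t]$. If $t\notin\Omega_0$, any $N_0$ exceeding their degrees in $t$ will do.

Otherwise $\Omega_0=\overline{\Q}$, and $t$ has positive Weil height by Kronecker's theorem. The polynomials $Q(\zeta,T)$ have bounded degree and coefficients of bounded height. So the roots of the nonzero ones have bounded height, whereas the height of $t^N$ tends to infinity.
\end{proof}

\begin{lemma}\label{unique}
Let $\iota,\iota':\kappa\to\Omega$ be embeddings of a field that is not locally finite. If $[\iota']=c[\iota]$ on $\kappa^\times$ for some $c\in\Q^\times$, then $\iota'=\Fr^n\circ\iota$ for some $n\in\Z$.
\end{lemma}

\begin{proof}
In characteristic zero, evaluation at $2$ gives $c=1$. In positive characteristic, take $\tau\in\kappa$ transcendental over $\F_p$, write $c=m/n$ in lowest terms with $n>0$, and choose $z$ with $z^n=\iota(\tau)$. Then $\iota'(\tau)=\zeta z^m$, and evaluation at $1-\tau$ gives
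\[ (1-\zeta z^m)^n=\zeta'(1-z^n)^m\qquad(\zeta,\zeta'\in\mu). \]
This is an identity in $\overline{\F}_p(z)$. Comparing zeros and poles away from $0$ and $\infty$, we find that $m>0$ and that $m,n$ have the same prime-to-$p$ part. So $c\in p^\Z$, and after composing with a power of $\Fr$ we may assume $c=1$.

In either case there is now a non-torsion $a\in\kappa^\times$ with $\iota(a)=\iota'(a)=:t$, namely $2$ or a power of $\tau$. Let $b\in\kappa^\times$ and write $\iota'(b)=\zeta\iota(b)$. Evaluation at $1-ba^N$ gives
\[ 1-\zeta\iota(b)t^N=\zeta_N(1-\iota(b)t^N)\qquad(\zeta_N\in\mu) \]
for all large $N$. Lemma \ref{generic} yields $\zeta=1$.
\end{proof}

\subsection{The additive structure}

Let $Z$ be an integral variety of positive dimension, with function field $K$, over a field $k$ that is not locally finite. Let $Y$ be a normal integral $\Omega$-variety with function field $E$. Let $q:Y\to Z$ be a continuous closed surjection such that $\dim q^{-1}(C)=\dim C$ for every locally closed $C\subseteq Z$. No relation between $k$ and $\Omega$ is assumed.

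\begin{prop}\label{add}
Let $\varphi:K^\times\to E^\times_\Q$ be a homomorphism satisfying the following conditions.
\begin{itemize}
\item[$(A)_\varphi$:] For every nonempty open $V\subseteq Z$, one has $\varphi(\cO(V)^\times)\subseteq\cO(q^{-1}V)^\times_\Q$.
\item[$(B)_\varphi$:] For every $y\in Y(\Omega)$, with $x=q(y)$, there is an injective linear map $\varphi_y:\kappa(x)^\times_\Q\to\Omega^\times_\Q$ such that $\varphi(f)(y)=\varphi_y(f(x))$ for all $f\in\cO_{Z,x}^\times$.
\end{itemize}
Then $\varphi=c[\rho]$ for some $c\in\Q^\times$ and some field embedding $\rho:K\to E^{\perf}$ with $\rho(k)\subseteq\Omega$. For each $y$, the map $\rho$ restricts to a local homomorphism $\cO_{Z,x}\to\cO_{Y,y}^{\perf}$, and the induced embedding $\iota_y:\kappa(x)\to\Omega$ satisfies $\varphi_y=c[\iota_y]$.
\end{prop}

\begin{proof}
We are free to multiply $\varphi$ by a nonzero rational number. Lifts are taken in an algebraic closure $\overline E$. An element of $K$ is called constant if it is algebraic over $k$, and an element of $E^\times_\Q$ is called constant if it lies in $\Omega^\times_\Q$.

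\smallskip
\emph{Step 1: $f$ is constant if and only if $\varphi(f)$ is.}
A nonconstant function on an integral variety takes all but finitely many geometric values. Suppose that $f$ is constant and $\varphi(f)$ is not. Then $\varphi(f)(y)=0$ at some $y$ lying over a point where $f$ is a unit. By $(B)_\varphi$, $f$ is a root of unity, so $\varphi(f)=0$, a contradiction. If $f$ is nonconstant, it takes both torsion and non-torsion values. Then $\varphi(f)(y)$ is zero for some $y$ and nonzero for others.

\smallskip
\emph{Step 2: there is an irreducible $P\in\Omega[T,S]$ such that, for every nonconstant $f$, suitable lifts $F$ of $\varphi(f)$ and $G$ of $\varphi(1-f)$ satisfy $P(F,G)=0$.}

Fix a non-torsion $a\in k^\times$. Choose lifts $t,u_N\in\Omega^\times$ of $\varphi(a)$ and $\varphi(1-a^N)$. By $(B)_\varphi$, $t\notin\mu$.

Given $f$, choose $V$ on which $f$ and $1-f$ are units, and choose any lifts $F,G$. They are units on the normalization $Y_1$ of $q^{-1}V$ in $E(F,G)$. For large $N$, the locus $f=a^N$ is a nonempty divisor in $V$. Its preimage in $Y_1$ contains a prime divisor $D_N$, on which $(F,G)$ takes values in $\mu t^N\times\mu u_N$. No coset of $\mu$ is cofinite in $\Omega$, so $(F,G)$ is constant on $D_N$.

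A dominant morphism to a surface is flat on a dense open subset of the source, so it contracts only finitely many prime divisors to points. Hence $F$ and $G$ satisfy an irreducible equation $P_f(F,G)=0$. The polynomial $P_f$ involves $S$ by Step 1, and it vanishes at a point of $\mu t^N\times\mu u_N$ for every large $N$.

For two nonconstant elements $f,g$, put
\[ Q(Z_1,Z_2,T):=\mathrm{Res}_S\bigl(P_f(T,S),\,P_g(Z_1T,Z_2S)\bigr). \]
For every large $N$ there are $\zeta_0,\zeta_1,\zeta_2\in\mu$ with $Q(\zeta_1,\zeta_2,\zeta_0t^N)=0$. Lemma \ref{generic}, applied to $Q(Z_1,Z_2,Z_0T)$, shows that $Q(\zeta_1,\zeta_2,T)=0$ for some $\zeta_1,\zeta_2\in\mu$. Thus $P_f(T,S)$ and $P_g(\zeta_1T,\zeta_2S)$ are proportional, which proves the assertion.

\smallskip
\emph{Step 3: after rescaling $\varphi$, there is an $A\in\Omega(z)^\times_\Q$ such that, for every nonconstant $f$, exactly one lift $\sigma(f)$ of $\varphi(f)$ satisfies}
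\begin{equation}\label{eqA}
\varphi(1-f)=A(\sigma(f)).
\end{equation}

In the function field of the curve $P=0$, choose $m\ge1$ such that $M:=\Omega(T,S^m)$ has minimal degree over $\Omega(T)$. Then $M=\Omega(T,S^{mm'})$ for all $m'\ge1$. In particular, $M/\Omega(T)$ is separable.

Fix a nonconstant $f$ and a lift $F$ of $\varphi(f)$. Step 2, applied to $a^Nf$, gives an $\Omega$-embedding $e_N:M\to\overline E$ with $e_N(T)\in\mu t^NF$. A power of $e_N(S^m)$ lies in $E$. So $e_N(M)$ lies between $\Omega(F)$ and its separable closure in $E(F)$. There are only finitely many such fields, whence $e_N(M)=e_{N'}(M)$ for some $N\ne N'$.

The automorphism $e_N^{-1}e_{N'}$ of $M$ multiplies $T$ by an element of $\Omega^\times\setminus\mu$. It therefore has infinite order, and it preserves the set of zeros and poles of $T$ on the smooth projective model of $M$. A hyperbolic curve has a finite automorphism group. So this model is $\mathbb P^1$, and $T$ has a single zero and a single pole. That is, $M=\Omega(z)$ with $T=z^n$, $n\ge1$. After replacing $\varphi$ by $\varphi/n$, equation \eqref{eqA} holds for at least one lift, with $A=[S^m]/mn$.

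The elements $f$ and $1-f$ are multiplicatively independent modulo constants. By Step 1, $A$ has a zero or a pole outside $\{0,\infty\}$. Hence the group $H:=\{\zeta\in\mu\mid A(\zeta z)=A(z)\}$ is finite, say of order $d$. Averaging over $H$ gives $A(z)=A_1(z^d)$. Replace $(\varphi,A)$ by $(d\varphi,dA_1)$. Then $H=1$, which gives the uniqueness.

\smallskip
\emph{Step 4: we may assume that $A=[1-z]$.}

Put $F=\sigma(f)$ and $G=\sigma(1-f)$. Then
\begin{equation}\label{sym}
[G]=A(F),\qquad [F]=A(G).
\end{equation}
By the first equation, every conjugate of $G$ over $\Omega(F)$ has the form $\zeta G$ with $\zeta\in\mu$. By the second, $A(\zeta G)=A(G)$, so $\zeta=1$. Thus $G$ is purely inseparable over $\Omega(F)$, and likewise $F$ over $\Omega(G)$. It follows that $G=B(F)^r$, where $B$ is a fractional linear function and $r\in p^\Z$. So $A=r[B]$, and $B$ is not a monomial.

The identity $1-1/f=-(1-f)/f$ gives
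\begin{equation}\label{inv}
A(\zeta/z)=A(z)-[z]
\end{equation}
for some $\zeta\in\mu$. Taking orders at $z=0$, we get $r(\mathrm{ord}_0B-\mathrm{ord}_\infty B)=1$. Hence $r=1$, and $(\mathrm{ord}_0B,\mathrm{ord}_\infty B)$ is $(0,-1)$ or $(1,0)$. Replacing $(\varphi,A(z))$ by $(-\varphi,-A(1/z))$ if necessary, we may assume that $B=\beta+\alpha z$ with $\alpha\beta\ne0$.

Now \eqref{sym} gives $\alpha^2\in\mu$, and \eqref{inv} gives $\beta/\alpha\in\mu$. So $A=[1-\zeta_0z]$ with $\zeta_0\in\mu$. Multiplying all $\sigma(f)$ by $\zeta_0$ proves the assertion. By uniqueness, we now have $\sigma(1-f)=1-\sigma(f)$. Also by uniqueness, $\sigma(f)$ is fixed by $\mathrm{Aut}(\overline E/E)$, so it lies in $E^{\perf}$.

\smallskip
\emph{Step 5: $\sigma$ extends to a field embedding.}

Let $f,g$ be nonconstant, and suppose that $1$, $F=\sigma(f)$ and $G=\sigma(g)$ are linearly independent over $\Omega$. By Step 1, $f/g$ and $(1-f)/(1-g)$ are nonconstant. Write their images under $\sigma$ as $\zeta F/G$ and $\zeta'(1-F)/(1-G)$. Computing $\varphi(g-f)$ from each of them, we get
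\[ [G-\zeta F]=[(1-G)-\zeta'(1-F)]. \]
Linear independence forces $\zeta'=1$, and then $\zeta=1$. Thus, under this hypothesis,
\begin{equation}\label{mult}
\sigma(f)=\sigma(f/g)\,\sigma(g).
\end{equation}

Fix a nonconstant $w\in K$ and a $\Q$-valued valuation $\nu$ of $\overline E$, trivial on $\Omega$, with $\nu(\sigma(w))>0$. Elements with distinct valuations are linearly independent. So \eqref{mult} shows that $\sigma$ is multiplicative on the semigroup $\{f\in K^\times\mid\nu(\varphi(f))>0\}$. This semigroup generates $K^\times$. Hence the restriction of $\sigma$ to it extends to a homomorphism $\rho:K^\times\to(E^{\perf})^\times$, and $[\rho]=\varphi$.

Let $g$ be nonconstant. The valuation $\nu$ takes only finitely many values on $\Omega+\Omega\sigma(g)$, so \eqref{mult} applies to $f=gw^N$ for large $N$. Therefore $\rho(g)=\sigma(g)$.

Put $\rho(0)=0$. If $f,g\in K^\times$ have nonconstant ratio, then
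\[ \rho(g-f)=\rho(g)\,\sigma(1-f/g)=\rho(g)-\rho(f). \]
If $f/g$ is a constant other than $1$, put $e=gw$. The pairs $(g,e)$, $(f,e)$ and $(g-e,f-e)$ have nonconstant ratios, and the same equation follows. Exchanging $f$ and $g$ gives $\rho(-1)=-1$. So $\rho$ is a field embedding, and $\rho(k)\subseteq\Omega$ by Step 1.

\smallskip
\emph{Step 6: local rings.}
By $(A)_\varphi$ and the normality of $Y$, the map $\rho$ sends $\cO_{Z,x}^\times$ into the units of $\cO_{Y,y}^{\perf}$. A local ring is additively generated by its units, so $\rho(\cO_{Z,x})\subseteq\cO_{Y,y}^{\perf}$. Suppose that $f(x)=0$, and put $b=\rho(f)(y)$. Applying $(B)_\varphi$ to $1+a^Nf$ gives $1+b\rho(a)^N\in\mu$ for all $N$. By Lemma \ref{generic}, $b=0$. So the homomorphism is local, and the formula for $\varphi_y$ follows from $(B)_\varphi$.
\end{proof}

\subsection{Sections of invertible motives}

Fix a prime $\ell$ invertible in $\Omega$.

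\begin{prop}\label{real}
Let $Y$ be a normal integral $\Omega$-variety. Let $L\in\DM(Y)$ be invertible, with $L_{y_0}\cong\G$ for some $y_0\in Y(\Omega)$. Assume one of the following conditions.
\begin{itemize}
\item[$(C)_L$:] The image of $\Hom_Y(\one,L)\to\Hom(\one,L_{y_0})$ has infinite dimension.
\item[$(D)_L$:] $\dim Y\ge2$, and every prime divisor of $Y$ has a dense open subset on which $L\cong\G$.
\end{itemize}
Then, for the normal integral $\Omega$-varieties $W$ over $Y$, there are linear maps
\[ r_W:\Hom_W(\one,L)\to\cO(W)^\times\otimes\Q_\ell \]
which commute with pull-back and have the following property. If $W$ is smooth and an isomorphism $L_W\cong\G$ is given, then $r_W(\{u\})=u\otimes c_W$ for all units $u$, with a fixed $c_W\in\Q_\ell^\times$.
\end{prop}

\begin{proof}
For a normal integral scheme $\mathcal W$ of finite type over $\Z[1/\ell]$, the groups $\cO(\mathcal W)^\times$ and $\mathrm{Pic}(\mathcal W)$ are finitely generated (cf.\ \cite{Ka}). The Kummer sequence therefore gives
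\begin{equation}\label{kummer}
H^1(\mathcal W,\Q_\ell(1))=\cO(\mathcal W)^\times\otimes\Q_\ell.
\end{equation}

Write $\Omega$ as the union of its finitely generated regular subrings $R$ containing $1/\ell$. By (M2), for a suitable $R$ the object $L\otimes\G^{-1}$ extends to an invertible object on a normal integral model $\mathcal Y$ of $Y$ over $R$, trivial along a section extending $y_0$. Its realization is an invertible complex, hence a shifted lisse sheaf of rank one. The shift is zero, as one sees along the section. Let $\chi$ be the corresponding character of $\pi_1(\mathcal Y)$.

Since $\mathcal Y$ is normal, $\pi_1(\mathcal Y)$ is a quotient of the fundamental group of its generic fibre. Hence the image $\Delta$ of $\pi_1(Y)$ is a normal subgroup, which generates $\pi_1(\mathcal Y)$ together with the image of the section. To prove that $\chi=1$, it thus suffices to prove that $\chi|_\Delta=1$. Suppose otherwise.

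Assume $(C)_L$. The module $\chi(1)$ has no $\Delta$-invariants, so inflation--restriction shows that $H^1(\mathcal Y,\chi(1))\to H^1(Y,\chi(1))$ is injective. This remains true when $R$ is enlarged, and the target has a fixed finite dimension. Take $n$ morphisms $\one\to L$ whose restrictions to $y_0$ are $\Q$-linearly independent. They are defined over some larger $R$. By \eqref{kummer} for $\Spec R$, their realizations are $\Q_\ell$-linearly independent. For large $n$ this is a contradiction.

Assume $(D)_L$. A nontrivial finite quotient of $\chi(\Delta)$ defines a connected \'etale cover of $Y$ of degree greater than one, which splits generically on every prime divisor. But the preimage of a general hyperplane section of an affine open subset of $Y$ is irreducible (\cite{Jo}, Th\'eor\`eme 6.3). This is again a contradiction.

So $\chi=1$; fix a trivialization of the sheaf. Define $r_W$ by spreading out a morphism to a normal model $\mathcal W$, realizing it, and applying \eqref{kummer}. By (M2), this is well defined and commutes with pull-back. An isomorphism $L_W\cong\G$ realizes to an automorphism of $\Q_\ell(1)[1]$ on a connected model, that is, to a nonzero scalar. The last assertion now follows from (M5).
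\end{proof}

\section{Proof of Theorem A}

Let $X$ and $X'$ be as in Theorem A. Fix a tensor triangulated equivalence
\[ \Phi:\DM(X)\to\DM(X'),\qquad\text{and put}\quad L:=\Phi(\G). \]
We recover in turn the topological space, the fibres of the Tate object, the function fields and the structure sheaf. This settles case (a), to which case (b) is then reduced.

\subsection{}
An \emph{idempotent algebra} is a morphism $e:\one\to A$ such that $e\otimes A$ is invertible (cf.\ \cite{BF}). A closed subset $i:Z\to X$ gives the example $\one_Z:=i_*\one$.

\begin{prop}[\textbf{Characterization of closed subsets}]\label{closed}
Every idempotent algebra in $\DM(X)$ is isomorphic to $\one\to\one_Z$ for a unique closed subset $Z$.
\end{prop}

\begin{proof}
Let $F$ be the fibre of $e$, so that $F\otimes A=0$. At a point $x$, the object $A_x$ is dualizable, and $A_x^\vee$ is a retract of $A_x^\vee\otimes A_x\otimes A_x^\vee$. Hence $F_x\otimes A_x^\vee=0$ and $\Hom(A_x,F_x[1])=0$. So $\one\cong F_x\oplus A_x$, and by (M3) exactly one of the summands vanishes.

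Put $Z=\{x\mid A_x\ne0\}$. By (M2), each irreducible closed subset has a dense open subset on which $A$ or $F$ vanishes. So $Z$ is constructible.

If $Z$ is not closed, there is a morphism from the spectrum of a discrete valuation ring to $X$ that sends only the generic point into $Z$. There $A$ becomes $j_!\one$, where $j$ is the inclusion of the generic point. The composite $\one\to j_!\one\to\one$ is invertible at the generic point and zero at the closed point. This contradicts $\End(\one)=\Q$. So $Z$ is closed, and localization gives $A\cong\one_Z$.
\end{proof}

We have $Z_1\subseteq Z_2$ if and only if $\one_{Z_1}\otimes\one_{Z_2}\cong\one_{Z_1}$. Thus $\Phi$ induces an isomorphism of the lattices of closed subsets, and hence a homeomorphism
\[ h:X\to X'. \]
We write $x'=h(x)$ and $W'=h(W)$.

For locally closed $W$, localization identifies $\DM(W)$ with the Verdier quotient of $\DM(X)$ by the objects annihilated by the fibre of $\one_{\overline W}\to\one_{\overline W\setminus W}$. So $\Phi$ induces tensor equivalences $\DM(W)\simeq\DM(W')$, again denoted by $\Phi$. They commute with restrictions, hence with the adjoints of restrictions. By (M2), we also obtain $\DM(\kappa(x))\simeq\DM(\kappa(x'))$ for every point $x$.

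\subsection{}
In \S\S\,2.2--2.4, $X$ and $X'$ lie over fields. By Proposition \ref{easy}, we may assume that they are reduced and that $k,k'$ are perfect. Replacing each base field by its algebraic closure in the ring of global functions, we may also assume that they are geometrically connected. Let $\Omega$ be an algebraic closure of $k'$.

\begin{prop}[\textbf{The Tate object on fibres}]\label{tate}
\leavevmode
\begin{itemize}
\item[(i)] Let $W\subseteq X$ be locally closed and $D\subseteq W$ a divisor. If $W,D,W',D'$ are smooth, then $L|_{D'}\cong\G$.
\item[(ii)] In case (a), let $y\in X'(\Omega)$ lie over $x'$. Then $L_y\cong\G$, and the composite
\[ \psi_y:\kappa(x)^\times_\Q\xrightarrow{\ \Phi\ }\Hom(\one,L_{x'})\to\Hom(\one,L_y)\cong\Omega^\times_\Q \]
is injective and well defined up to a factor in $\Q^\times$. In particular, $k'$ is not locally finite.
\end{itemize}
\end{prop}

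\begin{proof}
Assertion (i) holds because $\Phi$ commutes with $i^!$, and $i^!\one\cong\G^{-1}[-1]$ on both sides.

For (ii), choose a locally closed integral curve $C$ through $x$ such that $C\setminus\{x\}$ and $C'\setminus\{x'\}$ are smooth. Let $i$ and $j$ be the inclusions of $x$ and of its complement in $C$. Let $\pi$ be the projection to $x$ from its reduced preimage in the normalization of $C$. Proper base change and (M3) give
\[ i^*j_*\one\cong\pi_*(\one\oplus\G^{-1}); \]
the localization triangle splits because a point has trivial Picard group. The same formula holds for $C'$, and $\Phi$ matches the two left-hand sides.

By (M4), $\G^{-1}$ is a summand of $i^*j_*\one$. So $L_y^{-1}$ is a summand of $(\one\oplus\G^{-1})^{\oplus m}$ for some $m$. All these invertible objects have endomorphism ring $\Q$, whence $L_y\cong\one$ or $L_y\cong\G$. By (M4), the infinite-dimensional space $\kappa(x)^\times_\Q$ injects into $\Hom(\one,L_y)$. This excludes the first alternative and proves the rest.
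\end{proof}

\subsection{}
Assume (a). Let $Y$ be a connected component of the normalization of $X'_\Omega$. It lies over an irreducible component $Z'$ of $X'$. Let $K$ be the function field of $Z=h^{-1}(Z')$, and let $q:Y\to Z$ be the map induced by $h^{-1}$. For $y\in Y(\Omega)$, write $\psi_y$ for the map attached to the image of $y$ in $X'(\Omega)$.

\begin{prop}[\textbf{Reconstruction of functions on a component}]\label{component}
There is an embedding $\rho:K\to\Omega(Y)^{\perf}$ with $\rho(k)\subseteq\Omega$ and the following property. For every $y\in Y(\Omega)$, it induces a local homomorphism $\cO_{Z,q(y)}\to\cO_{Y,y}^{\perf}$ whose residue embedding $\iota_y$ satisfies $[\iota_y]\in\Q^\times\psi_y$.
\end{prop}

\begin{proof}
Fix $y_0\in Y(\Omega)$. The classes $\Phi\{a\}$, $a\in k^\times$, show that the pull-back of $L$ to $Y$ satisfies $(C)_L$. Proposition \ref{real} provides maps $r_W$, and a scalar $c_y\in\Q_\ell^\times$ for each $y\in Y(\Omega)$.

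Choose a $\Q$-linear map $\lambda:\Q_\ell\to\Q$ with $\lambda(c_{y_0})\ne0$. For $V\subseteq Z$ open and $f\in\cO(V)^\times$, put
\[ \varphi(f):=(1\otimes\lambda)\,r_{q^{-1}V}(\Phi\{f\}). \]
This defines a homomorphism on $K^\times$ which satisfies $(A)_\varphi$ and
\[ \varphi(f)(y)=\lambda(c_y)\,\psi_y\bigl(f(q(y))\bigr). \]

The group $\cO(Y)^\times/\Omega^\times$ is finitely generated, while $k^\times_\Q$ has infinite dimension. So $\varphi(b)$ is constant for some non-torsion $b\in k^\times$. It is nonzero at $y_0$, hence at every point. Thus $\lambda(c_y)\ne0$ for all $y$, and $(B)_\varphi$ holds. Since $Y\to Z'$ is integral and surjective, $q$ satisfies the assumptions of \S\,1.4. The assertion follows from Proposition \ref{add}.
\end{proof}

\subsection{}
We now glue these embeddings.

\begin{prop}[\textbf{Reconstruction of the structure sheaf}]\label{caseA}
In case (a), there is an isomorphism $X'^{\awn}\to X^{\awn}$ with underlying map $h^{-1}$. It identifies the constant fields $k$ and $k'$ of \S\,2.2.
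\end{prop}

\begin{proof}
Let $\rho_1,\dots,\rho_m$ be the embeddings given by Proposition \ref{component} for the components $Y_1,\dots,Y_m$ of the normalization of $X'_\Omega$. If two points of $\coprod Y_i$ have the same image in $X'(\Omega)$, their residue embeddings differ by a power of $\Fr$, by Lemma \ref{unique}. Since $X'_\Omega$ is connected, we may compose the $\rho_i$ with powers of $\Fr$ so that they all restrict to one embedding $\iota:k\to\Omega$. In positive characteristic, no nonzero power of $\Fr$ is trivial on $\iota(k)$. So $\iota_y$ now depends only on the point $y\in X'(\Omega)$.

Let $\gamma\in\mathrm{Gal}(\Omega/k')$. The maps $\psi_{\gamma y}$ and $\gamma\psi_y$ are proportional, so $\iota_{\gamma y}=\Fr^n\gamma\iota_y$ for some $n$. In particular, $\iota=\Fr^n\gamma\iota$. In positive characteristic, $\iota(k)$ contains an element transcendental over $\F_p$. Its $\gamma$-orbit is finite, which forces $n=0$. Thus $\iota_{\gamma y}=\gamma\iota_y$, and $\iota(k)\subseteq k'$.

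For $V\subseteq X$ open and $f\in\cO(V)$, consider the function $y\mapsto\iota_y(f(x))$ on $V'(\Omega)$, where $y$ lies over $x'$. On the normalization of $V'_\Omega$ it is given by the $\rho_i(f)$. Hence its $p^n$-th power $u$ is regular there for large $n$. Being Galois invariant, $u$ descends to the normalization of $V'$.

The morphism $\Spec\cO_{V'}[u]\to V'$ is finite and bijective on $\Omega$-points, so it is a universal homeomorphism. Therefore $u$ and its $p^n$-th root are sections of the structure sheaf of $V'^{\awn}$. Such sections are determined by their values at $\Omega$-points. So we have obtained a homomorphism of sheaves of rings, and it respects zero loci. It defines a morphism $X'^{\awn}\to X$, and hence a morphism
\[ g:X'^{\awn}\to X^{\awn} \]
with underlying map $h^{-1}$. The same construction for $\Phi^{-1}$ gives a morphism $g'$ in the opposite direction.

By Proposition \ref{tate} (i), we have $L_{x'}\cong\G$ at all but finitely many closed points $x$ of any curve in $X$. Such points are dense. At each of them, $\Phi$ induces an isomorphism $\kappa(x)^\times_\Q\to\kappa(x')^\times_\Q$. This isomorphism is proportional to $[g^*]$, and its inverse is proportional to $[g'^*]$. By Lemma \ref{unique}, $g'^*g^*$ is a power of $\Fr$ on $\kappa(x)$. This power is determined by the restriction of $g'^*g^*$ to $k$, so it is independent of $x$.

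By density, $g\circ g'$ is a power of the Frobenius automorphism of $X^{\awn}$. By symmetry the same holds for $g'\circ g$. So $g$ is an isomorphism, and $g^*(k)=k'$.
\end{proof}

\subsection{}
Now assume (b), so that $X$ and $X'$ are integral. We shall find generic fibres to which Proposition \ref{caseA} applies.

\begin{lemma}[\textbf{Characterization of characteristic zero}]\label{char}
A point $x$ has residue characteristic zero if and only if $x'$ does.
\end{lemma}

\begin{proof}
We claim that a field $\kappa$ has positive characteristic if and only if some object of $\DM(\kappa)$ of Euler characteristic $-4$ carries an action of a division algebra of dimension $8$ over $\Q$.

In characteristic $p$, take the pull-back of $h^1$ of an abelian surface over $\F_p$ with Weil number $\sqrt p$. The endomorphism algebra of this surface is a quaternion division algebra over $\Q(\sqrt p)$ (\cite{Wat}, Chapter 2). In characteristic zero, such an object and action would descend by (M2) to a subfield of $\mathbb C$. The Betti realization \cite{Ay1} would then show that the Euler characteristic is divisible by $8$.
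\end{proof}

Suppose that one of $X,X'$ is flat and of finite type over $\Z$. It has points of both kinds, so by Lemma \ref{char} the other is also flat and of finite type over $\Z$, and $h(X_\Q)=X'_\Q$. Otherwise both schemes are varieties. If one of the base fields is not locally finite, Proposition \ref{caseA} applies to $\Phi$ or to $\Phi^{-1}$. In the remaining case we have the following result.

\begin{prop}[\textbf{Reconstruction of fibrations}]\label{fibration}
In case (b), suppose that $X$ and $X'$ lie over locally finite fields $k$ and $k'$. There are a dense open $V\subseteq X$ and dominant morphisms $V\to\A^1_k$ and $V'\to\A^1_{k'}$ whose generic fibres correspond under $h$.
\end{prop}

\begin{proof}
Use the conventions of \S\,2.2, and put $Y=X'_\Omega$. Both $X$ and $X'$ are smooth in codimension one. By Proposition \ref{tate} (i), $L$ satisfies $(D)_L$ on $Y$, so Proposition \ref{real} applies.

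Let $s$ be a nonconstant unit on a dense open $V\subseteq X$. Call a prime divisor \emph{$s$-vertical} if $s$ restricts to a constant on it. Consider
\[ \alpha:=r_{V'_\Omega}(\Phi\{s\})\in\cO(V'_\Omega)^\times\otimes\Q_\ell. \]
Choose a prime divisor $D\subseteq V$ that is not $s$-vertical. The class $\{s\}$ is nonzero at its generic point. By (M4) and the last assertion of Proposition \ref{real}, $\alpha$ is nonzero on a small open subset of $D'_\Omega$. So we may write $\alpha=\sum_{i=1}^mu_i\otimes b_i$, with $m\ge1$, the $b_i$ linearly independent over $\Q$, and the $u_i$ non-torsion. As $\Omega^\times$ is torsion, $u_1$ is nonconstant.

If $D\subseteq V$ is $s$-vertical, then $s|_D$ is a root of unity, so $\{s\}|_D=0$. Hence $u_1$ and all its $\mathrm{Gal}(\Omega/k')$-conjugates are constant on every component of $D'_\Omega$. Some elementary symmetric function $s'\in\cO(V')$ of these conjugates is nonconstant. With finitely many exceptions, $h$ therefore sends $s$-vertical divisors to $s'$-vertical divisors.

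Apply the same argument to $\Phi^{-1}$ and $s'$. We obtain a nonconstant rational function $s''$ on $X$ such that, with finitely many exceptions, $h^{-1}$ sends $s'$-vertical divisors to $s''$-vertical divisors. The map $(s,s'')$ then contracts infinitely many prime divisors to points, so $s$ and $s''$ are algebraically dependent. Hence they have the same vertical divisors, with finitely many exceptions.

After shrinking $V$, the $s$-vertical divisors of $V$ thus correspond exactly to the $s'$-vertical divisors of $V'$. The generic fibres are the complements of the unions of these divisors.
\end{proof}

\subsection{}
It remains to extend the isomorphism of generic fibres.

\begin{proof}[Proof of Theorem A]
By Propositions \ref{easy} and \ref{caseA}, and by \S\,2.5, we may assume that (b) holds and that there are dominant morphisms $V\to B$ and $V'\to B'$ whose generic fibres correspond under $h$. Here either $V=X$ and $B=B'=\Spec\Z$, or $B$ and $B'$ are affine lines over locally finite fields.

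By (M2), the category of motives on a generic fibre is the colimit of the categories on its open neighbourhoods. So $\Phi$ induces an equivalence for the generic fibres, whose associated homeomorphism is the restriction of $h$. These fibres satisfy (a).

Let $K$ and $K'$ be the function fields of $X$ and $X'$. Let $K_0$ and $K_0'$ be the algebraic closures in them of the function fields of $B$ and $B'$. Call a prime divisor \emph{horizontal} if its generic point lies in the generic fibre. Proposition \ref{caseA} gives an isomorphism $\rho:K^{\perf}\to K'^{\perf}$, carrying $K_0^{\perf}$ onto $K_0'^{\perf}$, such that
\begin{equation}\label{div}
\rho(\cO_{X,D}^{\perf})=\cO_{X',D'}^{\perf}
\end{equation}
for every horizontal prime divisor $D$. We shall prove \eqref{div} for all prime divisors.

For a prime number $n$, put $\Psi_n(T)=1+T+\dots+T^{n-1}$. Let $f\in K\setminus K_0$. The rational map from $X$ to $\A^1_B$ given by $f$ is dominant, hence flat on a dense open subset. So $f$ restricts to a root of unity on only finitely many non-horizontal prime divisors. Each of these is a zero of $\Psi_n(f)$ for at most one $n$. The same applies to $\rho(f)$. Consequently, for all large primes $n$, the zero divisors of $\Psi_n(f)$ and $\Psi_n(\rho(f))$ are horizontal, and their supports correspond under $h$.

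Now let $D$ be a non-horizontal prime divisor. It is a variety of positive dimension over a locally finite field. Suppose that $f\in\cO_{X,D}\setminus K_0$ and that $f|_D$ is nonconstant. The zero divisors of the $\Psi_n(f)$, for large $n$, together meet $D$ in a dense subset. So those of the $\Psi_n(\rho(f))$ together meet $D'$ in a dense subset. But none of them passes through a point at which $1/\rho(f)$ is regular and vanishes. Hence $\rho(f)$ has no pole along $D'$.

The elements $f$ just considered generate the ring $\cO_{X,D}$. Indeed, they form the complement of the union of two proper subrings, so there is one, say $f_0$. For any $b\in\cO_{X,D}$, the element $b+f_0^m$ is another for all but at most two values of $m\ge1$. This proves the inclusion $\subseteq$ in \eqref{div}. Both sides are valuation rings of rank one, so they are equal.

Since $X$ is normal, $\cO(U)$ is the intersection of the rings $\cO_{X,D}$ over the prime divisors $D$ meeting $U$, for every nonempty open $U$. The same holds for $X'$. Thus $h$ and $\rho$ define an isomorphism $X'^{\awn}\cong X^{\awn}$.
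\end{proof}

\section{Further properties}

We extend Theorem A to motivic spectra, and show that a restriction over finite fields is necessary.

\subsection{}

\begin{prop}\label{SH}
Let $X$ and $X'$ satisfy (a) or (b). If $\SH(X)$ and $\SH(X')$, or their subcategories of compact objects, are equivalent as tensor triangulated categories, then $X^{\awn}\cong X'^{\awn}$.
\end{prop}

\begin{proof}
Passing to compact objects, tensoring with $\Q$ and splitting idempotents, we obtain an equivalence between the compact parts of $\SH(X)_\Q$ and $\SH(X')_\Q$. By Proposition \ref{closed} and connectedness, the factors $\DM(X)$ and $\DM(X')$ of (M6) are indecomposable as tensor categories. So the equivalence sends $\DM(X)$ either onto $\DM(X')$ or into $\SH(X')^-_\Q$. In the first case Theorem A applies. We exclude the second.

By Bachmann's theorem \cite{Bac}, $\SH(X')^-_\Q$ is the derived category of sheaves of $\Q$-vector spaces on the real spectrum of $X'$. Let $x\in X$ be closed, and let $A$ be the image of $\one_{\{x\}}$ in this category. If $C$ is the complement of a quasi-compact open subset of the real spectrum, then $\Q_C$ is a compact idempotent algebra. So $A\to A\otimes\Q_C$ corresponds to an idempotent algebra in $\DM(\kappa(x))$. It is therefore invertible or has zero target.

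Quasi-compact open subsets distinguish points, so $A$ has a nonzero stalk at exactly one point. This point is locally closed, being the support of a local section of a cohomology sheaf. The complexes whose other stalks vanish form a category equivalent to $D(\Q)$. Hence $\DM(\kappa(x))$ embeds fully faithfully in $D(\Q)$. This is impossible, because $\Hom(\G,\one[n])=0$ for all $n$.
\end{proof}

\subsection{}
The next example is obtained by regluing a scheme along an automorphism that the category does not detect. Wakabayashi \cite{Wak} uses this device for superschemes, with the fermionic involution in place of Frobenius.

\begin{prop}\label{twist}
For every prime $p$ and every $d\ge1$, there are integral affine varieties $X_0,X_1$ of dimension $d$ over $\F_p$ such that $\DM(X_0)\simeq\DM(X_1)$ but $X_0^{\awn}\not\cong X_1^{\awn}$.
\end{prop}

\begin{proof}
Let $k=\F_{p^2}$, choose distinct points $a,b\in\A^d(k)$, and put
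\[ X_i:=\Spec\{f\in k[T_1,\dots,T_d]\mid f(a)=f(b)^{p^i}\}\qquad(i=0,1). \]
The perfection of the first ring contains a field with $p^2$ elements, and that of the second does not. So $X_0^{\awn}\not\cong X_1^{\awn}$.

Write $\mathcal S(-)$ for the symmetric monoidal $\infty$-category $\SH(-)[1/p]$. By cdh descent (\cite{Ho}, Proposition 6.24),
\[ \mathcal S(X_i)\simeq\mathcal S(\A^d_k)\times_{\mathcal S(k)\times\mathcal S(k)}\mathcal S(k), \]
where the two functors are $(a^*,b^*)$ and $((\Fr^i)^*,\mathrm{id})$.

The relative Frobenius morphisms $W\to\Fr^*W$ form a natural transformation between product-preserving endofunctors of the category of smooth $k$-schemes. They are universal homeomorphisms, so pull-back along them is an equivalence on $\mathcal S(-)$ (\cite{EK}, Theorem 2.1.1). Hence they become invertible in $\mathcal S(k)$. Colimit-preserving tensor functors on $\mathcal S(k)$ are determined by their restrictions to smooth $k$-schemes \cite{Ro}. So $\Fr^*\simeq\mathrm{id}$ as tensor functors, and $\mathcal S(X_0)\simeq\mathcal S(X_1)$. In characteristic $p$ the second factor in (M6) vanishes. Rationalizing and taking compact objects therefore gives $\DM(X_0)\simeq\DM(X_1)$.
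\end{proof}

\end{document}
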